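\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Fan}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Garsia}{\mathscr{G}}
\newcommand{\RP}{\RR\mathrm{P}^2}
\newcommand{\init}{\operatorname{in}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\wt}{\operatorname{wt}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
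\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\newtheorem*{remark}{Remark}

\title{Comparing the topology of a projective variety\\ and its squarefree initial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A squarefree initial ideal of a homogeneous ideal determines a simplicial complex $\Delta$. We ask how much of the topology of $\Delta$ is intrinsic to the projective variety $X$ that the ideal defines. The homotopy type is not: one prime ideal can have both a contractible and a noncontractible initial complex, and a weighted projective space can have an initial complex with torsion in its homology. However, we prove that the fundamental group of $\Delta$ is always that of $X$ (up to profinite completion, in positive characteristic). In particular, every normal complex projective variety with a squarefree initial ideal is simply connected. The examples come from transferring a monomial basis in the manner of A.~Garsia. The theorem on fundamental groups comes from counting square-integrable sections on the universal cover of $X$ according to their initial monomials.
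\end{abstract}

\tableofcontents

\section{Introduction}

The face ring of a boolean complex is an algebra with straightening law (ASL), and as such it degenerates to the Stanley--Reisner ring of the barycentric subdivision \cite{stanley}. B.~Blum-Smith and S.~Marques \cite{BM} study how much of the algebra survives this degeneration. In their setting the topology survives automatically, since the two complexes are homeomorphic. Many other rings have squarefree Gr\"obner degenerations, including all graded ASLs, and each such degeneration produces a simplicial complex $\Delta$, which we call an \emph{initial complex}. It depends on a choice of generators and of term order. Here we ask: \emph{does its topology depend on these choices?}

Write the ring as $S/I$, and let $X=\Proj S/I$. M.~Kalkbrener and B.~Sturmfels \cite{KS} showed that $\Delta$ is pure and strongly connected when $I$ is prime; see \cite{ANR} for more on connectedness. A.~Conca and M.~Varbaro \cite{CV} proved that the local cohomology modules of $S/I$ and of $\kk[\Delta]$ have the same Hilbert functions. By Hochster's formula, the Betti numbers of $\Delta$ over the ground field $\kk$ are therefore the numbers $\dim H^i(X,\OO_X)$. A.~Constantinescu, E.~De~Negri and Varbaro \cite{CDV} asked which complexes arise from smooth varieties, and conjectured that they are Cohen--Macaulay and acyclic over $\kk$. This was proven for curves in \cite{HTVW}, and recently in characteristic zero by R.~Ramkumar \cite{ramkumar}, through a study of mixed Hodge structures.

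These results concern connectedness, and cohomology over the ground field. In two basic cases much more is true. The initial complexes of a toric ideal all triangulate the same polytope \cite[Chapter~8]{sturmfels}, and a degree reverse lexicographic initial complex of a prime ideal is a cone \cite[Section~3]{CDV}. This suggests the following.

\begin{question}\label{q:main}
Is the homotopy type of an initial complex determined by $X$? Is its fundamental group?
\end{question}

We answer both parts, the first negatively and the second positively. Below, $\Sigma$ denotes suspension.

\begin{theorem}[Negative result]\label{thm:negative}
Let $\kk$ be a field of characteristic different from $2$.
\begin{enumerate}
\item There is a homogeneous prime ideal $I$ in a standard graded polynomial ring $S$, with $S/I$ normal and Cohen--Macaulay of dimension $4$, that has a contractible initial complex for one term order, and an initial complex homotopy equivalent to $\Sigma\RP$ for another.
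\item The weighted projective space $\PP(2,2,2,2,3,3,3)$ has a projective embedding whose ideal has an initial complex homotopy equivalent to $\Sigma^2\RP$.
\end{enumerate}
\end{theorem}

Over $\CC$ we give $X$ the Euclidean topology. The degeneration then provides a map $\mu:X\to|\Delta|$ (see Setup~\ref{set:mu}).

\begin{theorem}[Positive result]\label{thm:positive}
Let $\kk$ be algebraically closed, let $I$ be a homogeneous ideal in a positively graded polynomial ring $S$ over $\kk$, and let $\Delta$ be an initial complex of $I$. Suppose $X=\Proj S/I$ is nonempty and connected.
\begin{enumerate}
\item If $\kk=\CC$, then $\mu$ induces an isomorphism $\pi_1(X)\cong\pi_1(|\Delta|)$.\label{item:pi1}
\item If $\kk=\CC$, then for every complex local system $E$ of finite rank on $|\Delta|$, the natural map $H^*(|\Delta|,E)\to H^*(X,\OO_X\otimes\mu^*E)$ is an isomorphism.\label{item:cohomology}
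\item For any $\kk$, the \'etale fundamental group of $X$ is the profinite completion of $\pi_1(|\Delta|)$.\label{item:etale}
\end{enumerate}
\end{theorem}

There is no hypothesis on the term order or on the singularities of $X$, which may be reducible and need not be equidimensional. Thus any two initial complexes of $X$ over $\CC$, even for different embeddings, have the same fundamental group and the same complex cohomology with local coefficients. By Theorem~\ref{thm:negative}, their second homotopy groups may differ.

\begin{cor}\label{cor:main}
Let $\kk=\CC$.
\begin{enumerate}
\item A connected normal projective variety with a squarefree initial ideal is simply connected, and so is each of its initial complexes.
\item If $R$ is a graded ASL on a finite poset $P$ and $\Proj R$ is connected, then $\pi_1(\Proj R)$ is the fundamental group of the order complex of $P$. If $R$ is a domain, this group is trivial.
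\end{enumerate}
\end{cor}

The substance of Theorem~\ref{thm:positive} is the injectivity in parts~\ref{item:pi1} and~\ref{item:etale}. It fails for general flat degenerations: a smooth plane cubic, with fundamental group $\ZZ^2$, degenerates to a triangle of lines. Nor can it be read from the cohomology of $\OO_X$, which does not distinguish an Enriques surface from a rational one. Part~\ref{item:cohomology} is easier. It follows from a base change argument going back to Du~Bois and Jarraud \cite{DJ}, and for constant coefficients the equality of dimensions is in \cite{CV}.

The examples in Theorem~\ref{thm:negative} are covers with group $(\ZZ/2)^2$, branched along three hypersurfaces. According to the choice of initial terms for the three equations, the four sheets are glued together in the limit in different patterns. We verify this with a variant of Garsia's transfer of bases \cite{garsia}, in the filtered form given to it in \cite[Section~3]{BM}.

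For Theorem~\ref{thm:positive}, we assign an initial monomial to each square-integrable section of $\OO(m)$ on the universal cover of $X$. Only standard monomials occur, and each accounts for von Neumann dimension at most $1$. By the $L^2$ index theorem, the total dimension equals the number of standard monomials. So all these inequalities are equalities, and this forces the cover to extend across the degeneration. Proving simple connectedness by computing Euler characteristics on covers is an idea of J.-P.~Serre \cite{serre}, used in $L^2$ form by F.~Campana \cite{campana} and S.~Takayama \cite{takayama}. What we add is the monomial-by-monomial count.

Section~\ref{sec:background} fixes notation and constructs $\mu$. Sections~\ref{sec:transfer} and~\ref{sec:L2} supply one tool for each theorem: the transfer of bases, and the count of square-integrable sections. Section~\ref{sec:counterex} proves Theorem~\ref{thm:negative}, and ends with two questions that we leave open. Section~\ref{sec:positive} proves Theorem~\ref{thm:positive} and Corollary~\ref{cor:main}.

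\section{Setup and background}\label{sec:background}

\subsection{Initial complexes}

\begin{setup}[Initial complexes; standard monomials]\label{set:initial}
Let $S=\kk[x_0,\dots,x_n]$ be graded by positive integer degrees, and let $I$ be a homogeneous ideal. If, for some term order, $\init(I)$ is the Stanley--Reisner ideal $I_\Delta$ of a simplicial complex $\Delta$, we call $\Delta$ an \emph{initial complex} of $I$, and also of $S/I$ and of $\Proj S/I$. We use this term only for squarefree initial ideals. Variables are allowed to lie in $\init(I)$, in which case they are not vertices of $\Delta$. The monomials supported on faces of $\Delta$ are the \emph{standard monomials}. They form a basis of $S/I$, and $S/I$ is reduced.

A graded ASL on a poset $P$ has the order complex of $P$ as an initial complex; see \cite{DEP} and \cite[Section~3]{CV}.
\end{setup}

\begin{example}\label{ex:nodal}
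The nodal cubic $x_0x_1x_2+x_1^3+x_2^3=0$, considered in \cite{CDV}, has lexicographic initial ideal $(x_0x_1x_2)$. Here $\Delta$ is the boundary of a triangle, and over $\CC$ the curve is a sphere with two points identified. Both have fundamental group $\ZZ$.
\end{example}

The following standard device lets us pass to a standard grading.

\begin{lemma}\label{lem:veronese}
Given $S$, there are an integer $N$ and a graded surjection $T\to S^{(N)}$ from a standard graded polynomial ring onto the $N$th Veronese subring, with the following property. If $\Delta$ is an initial complex of an ideal $I\subset S$, then some subdivision of $\Delta$ is an initial complex of the kernel $J$ of $T\to (S/I)^{(N)}$.
\end{lemma}

\begin{proof}
Some dilation of any lattice polytope has a regular unimodular triangulation \cite[Chapter~III]{KKMS}. So for suitable $N$, the simplex $\{a\in\RR_{\geq0}^{n+1}:\deg a=N\}$ has such a triangulation $\TT$, defined by a height function on its lattice points. Give $T$ one variable for each lattice point. Every monomial of $S^{(N)}$ is the image of exactly one monomial of $T$ supported on a simplex of $\TT$, and this is its unique preimage of least total height.

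Order the monomials of $T$ by their images in $S$, then by height, then by any fixed term order. Let $\Delta'$ be the subcomplex of $\TT$ that subdivides $\Delta$. The monomials supported on $\Delta'$ map bijectively to the standard monomials in $S^{(N)}$, so they are a basis of $T/J$. A monomial not supported on $\TT$ is congruent mod $J$ to one with the same image and smaller height. A monomial supported on $\TT$ but not on $\Delta'$ has its image in $\init(I)$, so it is congruent to a combination of monomials with smaller images. Hence $\init(J)=I_{\Delta'}$.
\end{proof}

\subsection{The Gr\"obner family}\label{sec:family}

In this subsection, $S$ is standard graded and $\init(I)=I_\Delta$.

\begin{setup}[The family]\label{set:family}
Choose $w\in\NN^{n+1}$ that induces the given term order on all monomials up to a sufficiently large degree. We write $x_i$ for the coordinates on $X\subset\PP^n$, and $\xi_i$ for those on a second copy of $\PP^n$. Let $\XX\subset\PP^n\times\mathbb A^1$ be the closure of the image of the embedding
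\[
X\times\mathbb G_m\to\PP^n\times\mathbb A^1,\qquad (x,t)\mapsto([t^{w_0}x_0:\dots:t^{w_n}x_n],t).
\]
Then $\XX$ is flat over $\mathbb A^1$, its fiber $X_1$ is $X$, and its fiber $X_0$ is $\Proj\kk[\Delta]$ \cite[Theorem~15.17]{eisenbud}. Thus $X_0$ is the reduced union of the coordinate subspaces $\PP^F=\{\xi_i=0\text{ for }i\notin F\}$, for $F\in\Delta$. The scaling action of $\mathbb G_m$ on $t$ extends to $\XX$, where it acts on $\xi_i$ with weight $w_i$.
\end{setup}

\begin{observation}\label{obs:closed}
If $t$ is a nonzerodivisor in a ring $O$ and $O/tO$ is reduced, then $O$ is integrally closed in $O[1/t]$.
\end{observation}

Indeed, if $f/t^k$ is integral with $k\geq1$, then $f$ is nilpotent mod $t$, so it is divisible by $t$. The observation applies to the local rings of $\XX$, algebraic or analytic.

\begin{setup}[The map $\mu$]\label{set:mu}
Let $\kk=\CC$. Since $\XX\setminus X_0\cong X\times\CC^\times$, the space $\XX$ deformation retracts onto $\{|t|\leq\epsilon\}$. Since $|t|$ is a proper semialgebraic function, for small $\epsilon$ this set in turn deformation retracts onto $X_0$. We define $\mu$ to be the composite
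\[
X=X_1\hookrightarrow\XX\simeq X_0\longrightarrow|\Delta|,
\]
where the last map sends $\xi$ to the point with barycentric coordinates $|\xi_i|^2/\sum_j|\xi_j|^2$.
\end{setup}

\begin{lemma}\label{lem:special-fiber}
The map $X_0\to|\Delta|$ is an isomorphism on fundamental groups. For every local system $E$ of finite rank on $|\Delta|$, it induces an isomorphism $H^*(|\Delta|,E)\to H^*(X_0,\OO_{X_0}\otimes E)$.
\end{lemma}

\begin{proof}
The map sends each $\PP^F$ onto the simplex $F$, and both are simply connected. So covering spaces of $X_0$ and of $|\Delta|$ are described by the same gluing data over the poset of nonempty faces.

For a simplex, the second assertion says that $H^*(\PP^F,\OO)=\CC$. The general case follows by induction on the number of faces and the five lemma. Here we use the Mayer--Vietoris sequence $0\to\OO_{A\cup B}\to\OO_A\oplus\OO_B\to\OO_{A\cap B}\to0$ for unions $A,B$ of coordinate subspaces, whose intersection is reduced.
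\end{proof}

\section{Mirrored fans; transferring bases}\label{sec:transfer}

Our examples will degenerate first to rings attached to spaces made of several copies of a simplex. In this section we show that any such degeneration can be refined to a squarefree initial ideal. The spaces are instances of the construction from a mirror structure in \cite[Chapter~5]{davis}.

\begin{definition}[Mirrored fans]\label{def:mirrored}
Fix a finite group $G$, and a linear form $\deg$ on $\RR^r$ with positive integer coefficients. A \emph{mirrored fan} is a rational fan $\Fan$ with support $\RR^r_{\geq0}$, together with a subgroup $G_\sigma\subseteq G$ for each cone $\sigma$, such that $G_{\{0\}}=G$, and $G_\tau\supseteq G_\sigma$ whenever $\tau$ is a face of $\sigma$. The \emph{carrier} of a point $a$ is the smallest cone $\sigma$ containing it, and we put $G_a:=G_\sigma$. The \emph{space} of the mirrored fan is
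\[
K:=\big(G\times\{a\in\RR^r_{\geq0}:\deg a=1\}\big)\big/\big((g,a)\sim(gh,a)\text{ for }h\in G_a\big).
\]
Its \emph{face ring} is
\[
\kk[K]:=\bigoplus_{a\in\NN^r}\kk[K]_a,\qquad \kk[K]_a:=\{\text{functions }G/G_a\to\kk\}\cdot x^a.
\]
Functions are multiplied pointwise on $G$, and $x^ax^{a'}$ is $x^{a+a'}$ if $a,a'$ lie in a common cone, and zero otherwise. We grade $\kk[K]$ by $\deg$.
\end{definition}

\begin{example}
Take $G=\ZZ/2$ and the fan of faces of $\RR^2_{\geq0}$, with $G_a=G$ on the axes and $G_a$ trivial in the interior. Then $K$ consists of two edges with the same endpoints, and $\kk[K]$ is the face ring of this boolean complex, the running example of \cite{BM}.
\end{example}

\begin{definition}[Modeled rings]\label{def:modeled}
A graded $\kk$-algebra $R$ is \emph{modeled on} $K$ if there are a graded linear isomorphism $\Garsia:\kk[K]\to R$ with $\Garsia(1)=1$, and a function $\varphi:\NN^r\to\ZZ$ that is additive on each cone of $\Fan$, such that
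\begin{equation}\label{eq:modeled}
\Garsia(f)\Garsia(f')-\Garsia(ff')\in\bigoplus_{\varphi(c)<\varphi(a)+\varphi(a')}\Garsia(\kk[K]_c)
\qquad\text{for }f\in\kk[K]_a,\ f'\in\kk[K]_{a'}.
\end{equation}
\end{definition}

Condition \eqref{eq:modeled} is patterned on the basic property of the Garsia transfer in \cite[Section~3]{BM}. By induction, it holds for products with any number of factors.

\begin{prop}\label{prop:transfer}
If $R$ is modeled on $K$, then $R$ has a positively graded presentation with an initial complex homeomorphic to $K$.
\end{prop}

\begin{proof}
By a sequence of star subdivisions, pass from $\Fan$ to its barycentric subdivision, and then to a unimodular fan $\TT$. Such a refinement is projective \cite[Section~11.1]{CLS}. So there is a function $\psi:\NN^r\to\ZZ$, additive on each cone of $\TT$, such that $\psi(\sum a_i)<\sum\psi(a_i)$ whenever the $a_i$ lie in a common cone of $\Fan$ but in no common cone of $\TT$.

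Suppose $a$ lies in the relative interior of the cone of $\TT$ with primitive generators $\rho_1,\dots,\rho_j$. Because $\TT$ refines the barycentric subdivision, the carriers of the $\rho_i$ in $\Fan$ form a chain, and the largest is the carrier of $a$. Thus
\begin{equation}\label{eq:intersection}
G_a=G_{\rho_1}\cap\dots\cap G_{\rho_j}.
\end{equation}
Let $\Delta$ have as vertices the pairs $(\rho,C)$, with $\rho$ a primitive ray generator of $\TT$ and $C\in G/G_\rho$. A set of such pairs is a face if the $\rho$'s span a cone of $\TT$ and the $C$'s have a common element. By \eqref{eq:intersection}, the faces lying over a cone correspond to the cosets of the subgroup attached to its interior, so $\Delta$ triangulates $K$.

Let $S$ be the polynomial ring on the vertices of $\Delta$, and map the variable $(\rho,C)$ to $\Garsia(1_Cx^\rho)\in R$, where $1_C$ is the indicator function. Give this variable the weights $\deg\rho$, $\varphi(\rho)$ and $\psi(\rho)$. Order monomials by these three weights in turn, breaking ties by any term order. For a monomial $M$ with factors $(\rho_i,C_i)$, set $f_M:=\prod 1_{C_i}x^{\rho_i}\in\kk[K]$ and $a:=\sum\rho_i$. By \eqref{eq:modeled}, the image of $M$ in $R$ is $\Garsia(f_M)$, up to terms in $\Garsia(\kk[K]_c)$ with $\varphi(c)<\varphi(M)$.

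If $M$ is supported on $\Delta$, then $f_M=1_Cx^a$ for a coset $C$ of $G_a$, and $M$ has the same three weights as $a$. By unimodularity and \eqref{eq:intersection}, these $f_M$ run once through a basis of $\kk[K]$. By triangularity in each degree, the monomials supported on $\Delta$ map to a basis of $R$, and those with $\varphi(M)<\lambda$ span $\bigoplus_{\varphi(c)<\lambda}\Garsia(\kk[K]_c)$.

If $M$ is not supported on $\Delta$, then either $f_M=0$, or the $\rho_i$ lie in a common cone of $\Fan$ but not of $\TT$. In the second case $f_M$ is a combination of elements $f_{M'}$, with $M'$ supported on $\Delta$, $\varphi(M')=\varphi(M)$, and $\psi(M')=\psi(a)<\psi(M)$. In both cases the image of $M$ is a combination of the images of smaller monomials supported on $\Delta$. Therefore the kernel of $S\to R$ has initial ideal $I_\Delta$.
\end{proof}

\section{Counting square-integrable sections}\label{sec:L2}

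Let $X\subset\PP^n$ be a reduced complex projective scheme, and let $\tilde X\to X$ be a Galois covering space with group $\Gamma$, possibly infinite. Pull back $\OO(m)$ and its Fubini--Study metric to $\tilde X$. Let $H(m)$ be the space of holomorphic sections $s$ such that
\begin{equation}\label{eq:L2}
\sum_{\gamma\in\Gamma}\ \sup_{\gamma B}|s|^2<\infty\qquad\text{for every compact }B\subset\tilde X.
\end{equation}
This is a Hilbert $\Gamma$-module under the $L^2$ norm, and each sum \eqref{eq:L2} is bounded by a constant times $\|s\|^2$.

We use three properties of the von Neumann dimension $\dim_\Gamma$; see \cite[Section~1.1]{luck}. It is additive for a closed submodule and its quotient. It cannot decrease along a bounded equivariant injection. For a subgroup $\Gamma'$, the right $\Gamma'$-invariant functions in $\ell^2(\Gamma)$ have dimension $1/|\Gamma'|$, interpreted as $0$ if $\Gamma'$ is infinite.

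M.~Atiyah's index theorem \cite{atiyah} was extended to coherent sheaves on singular spaces by Campana and J.-P.~Demailly, and by P.~Eyssidieux. We need their results in the following form.

\begin{theorem}[\cite{CD,eyssidieux}]\label{thm:L2}
A coherent sheaf $\FF$ on $X$ has $L^2$ cohomology modules on $\tilde X$, of finite $\Gamma$-dimensions $h^i_{(2)}(\FF)$, with $h^0_{(2)}(\OO(m))=\dim_\Gamma H(m)$. They have these properties.
\begin{enumerate}
\item Short exact sequences of sheaves give long exact sequences, along which $\Gamma$-dimension is additive.\label{L2:exact}
\item If $f:Z\to X$ is projective and $\mathcal G$ is coherent on $Z$ with $R^jf_*\mathcal G=0$ for $j>0$, then $h^i_{(2)}(f_*\mathcal G)=h^i_{(2)}(\mathcal G)$, the latter computed on the pulled-back covering.\label{L2:leray}
\item For any Galois covering of a smooth projective variety $Z$ and any ample line bundle $A$ on $Z$, we have $h^i_{(2)}(\omega_Z\otimes A)=0$ for $i>0$.\label{L2:kodaira}
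\item $\sum_i(-1)^ih^i_{(2)}(\FF)=\chi(X,\FF)$.\label{L2:index}
\end{enumerate}
\end{theorem}

\begin{prop}\label{prop:count}
For all sufficiently large $m$, we have $\dim_\Gamma H(m)=\chi(X,\OO(m))$.
\end{prop}

\begin{proof}
Call $\FF$ \emph{good} if $h^i_{(2)}(\FF(m))=0$ for $i>0$ and $m\gg0$. By property~\ref{L2:index}, it suffices to show that every coherent sheaf is good. We use the usual induction on the dimension of the support. Extensions of good sheaves are good by property~\ref{L2:exact}, so we may assume that $\FF$ is torsion-free of rank one on an integral subvariety $V$.

Choose a projective resolution $f:Z\to V$ and an ample line bundle $A$ on $Z$, and put $\FF':=f_*(\omega_Z\otimes A)$. The higher direct images of $\omega_Z\otimes A$ vanish by relative Kodaira vanishing. So $\FF'$ is good, by properties~\ref{L2:leray} and~\ref{L2:kodaira}. For large $k$ there is a nonzero map $\FF'(-k)\to\FF$. It is injective and its cokernel has smaller support, so $\FF$ is good.
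\end{proof}

\section{The counterexample}\label{sec:counterex}

We now prove Theorem~\ref{thm:negative}. Throughout, $\operatorname{char}\kk\neq2$. The rings we use define bidouble covers in the sense of F.~Catanese \cite{catanese}; for non-normal abelian covers in general, see \cite{AP}.

\begin{setup}[The two rings]\label{set:rings}
Give $u_1,u_2,u_3,v$ degree $1$ and $s_1,s_2,s_3$ degree $3$. We consider two choices of a polynomial ring $A$ and elements $b_1,b_2,b_3\in A$:
\begin{align}
A&=\kk[u_1,u_2,u_3,v], & b_j&=u_j^2v+u_1u_2u_3;\label{eq:first}\\
A&=\kk[u_1,u_2,u_3,v,s_1,s_2,s_3], & b_j&=u_j^2v+u_1u_2u_3+s_j.\label{eq:second}
\end{align}
In either case, form the subring of $A[y_1,y_2,y_3]/(y_j^2-b_j)$ consisting of the elements even in the $y$'s. With $z_{jk}:=y_jy_k$ of degree $3$, this subring is
\[
A\oplus Az_{12}\oplus Az_{13}\oplus Az_{23},\qquad z_{jk}^2=b_jb_k,\quad z_{jk}z_{jl}=b_jz_{kl},
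\]
where $\{j,k,l\}=\{1,2,3\}$. Call it $R_1$ in case \eqref{eq:first} and $R_2$ in case \eqref{eq:second}. It has a basis consisting of the monomials $x^c$ of $A$ and the products $x^cz_{jk}$. We call these the \emph{basic elements}.
\end{setup}

\begin{lemma}\label{lem:rings}
The ring $R_1$ is a normal Cohen--Macaulay domain of dimension $4$, and $\Proj R_2=\PP(2,2,2,2,3,3,3)$.
\end{lemma}

\begin{proof}
In case \eqref{eq:first}, the elements $b_j=u_j(u_jv+u_ku_l)$ are squarefree and pairwise coprime. So the complete intersection $A[y]/(y_j^2-b_j)$ is regular in codimension one. It is therefore normal, and being positively graded it is a domain. Its invariant subring $R_1$ is then a normal domain, and it is free over $A$.

In case \eqref{eq:second}, the equations eliminate the $s_j$, leaving $\kk[u_1,u_2,u_3,v,y_1,y_2,y_3]$. With degrees $2,2,2,2,3,3,3$, the even part is the second Veronese subring.
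\end{proof}

\begin{setup}[Two weights]\label{set:weights}
Define linear forms $\ell$ and $\varphi^\pm$ on exponent vectors by their values on the variables:
\[
\begin{array}{c|rrr}
 & u_j & v & s_j\\ \hline
\ell & -2 & -1 & 1\\
\varphi^+ & -2 & -1 & -6\\
\varphi^- & 2 & 1 & -8
\end{array}
\]
Thus $\varphi^+-\varphi^-=2\ell$. For $j,k\in\{1,2,3\}$, possibly equal, let $p^+_{jk}$ be the exponent vector of $u_ju_kv$, and let $p^-_{jk}$ be that of $u_1u_2u_3$. For either sign, $x^{p^\pm_{jj}}$ is the unique term of $b_j$ on which $\varphi^\pm$ is largest.

Let $G:=\{\pm1\}^3/\{\pm(1,1,1)\}$, a Klein four-group. Let $g_j\in G$ be the class of the sign change in coordinate $j$, and let $\chi_{jk}$ be the character $\epsilon\mapsto\epsilon_j\epsilon_k$. We attach to each basic element $e$ a character $\chi_e$ and two exponent vectors $a^\pm(e)$:
\[
\chi_e=1,\ \ a^\pm(e)=c\quad\text{if }e=x^c;\qquad\qquad
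\chi_e=\chi_{jk},\ \ a^\pm(e)=c+p^\pm_{jk}\quad\text{if }e=x^cz_{jk}.
\]
Finally, put $\wt^\pm(e):=\varphi^\pm(a^\pm(e))$.
\end{setup}

For either sign we have $2p_{jk}=p_{jj}+p_{kk}$ and $p_{jk}+p_{jl}=p_{jj}+p_{kl}$. The relations in Setup~\ref{set:rings} therefore give the following.

\begin{observation}\label{obs:products}
Fix a sign. The product of basic elements $e,e'$ is the basic element with character $\chi_e\chi_{e'}$ and exponent vector $a^\pm(e)+a^\pm(e')$, plus a combination of basic elements with smaller $\wt^\pm$.
\end{observation}

For a nonnegative vector $a$, define subgroups of $G$ by
\[
G_a^+:=\begin{cases}G&\text{if }a_v=0,\\ \langle g_j:a_{u_j}=0\rangle&\text{otherwise,}\end{cases}
\qquad
G_a^-:=\begin{cases}G&\text{if some }a_{u_j}=0,\\ \{1\}&\text{otherwise.}\end{cases}
\]
The character $\chi_{jk}$ is nontrivial on $g_j$ and $g_k$, and trivial on $g_l$. So for integral $a$,
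\begin{equation}\label{eq:characters}
\chi_{jk}\text{ is trivial on }G_a^\pm\iff a\geq p^\pm_{jk}\text{ coordinatewise.}
\end{equation}

Let $K^\pm$ be the space of the fan of faces of $\RR^4_{\geq0}$, with the subgroups $G_a^\pm$. Let $K$ be the space of the fan obtained by cutting $\RR^7_{\geq0}$ into the cones $\sigma^+=\{\ell\geq0\}$ and $\sigma^-=\{\ell\leq0\}$, with
\[
G_a:=G_a^+\ \text{ if }\ell(a)>0,\qquad G_a:=G\ \text{ if }\ell(a)=0,\qquad G_a:=G_a^-\ \text{ if }\ell(a)<0.
\]
Since $\operatorname{char}\kk\neq2$, each of the three face rings has a basis consisting of the elements $\chi x^a$, where $\chi$ is a character of $G$ that is trivial on the subgroup attached to $a$.

\begin{prop}\label{prop:models}
The ring $R_1$ is modeled on both $K^+$ and $K^-$. The ring $R_2$ is modeled on $K$.
\end{prop}

\begin{proof}
For $R_1$, fix a sign. By \eqref{eq:characters}, the assignment $e\mapsto\chi_ex^{a^\pm(e)}$ is a bijection from the basic elements to our basis of $\kk[K^\pm]$. Let $\Garsia$ be its inverse, and let $\varphi=\varphi^\pm$. Then \eqref{eq:modeled} is Observation~\ref{obs:products}.

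For $R_2$ we use both signs at once, with $\varphi:=\max(\varphi^+,\varphi^-)$. If $e=x^cz_{jk}$, then
\[
\ell(a^+(e))=\ell(c)-5,\qquad \ell(a^-(e))=\ell(c)-6,\qquad \wt^+(e)-\wt^-(e)=2\ell(c)-11.
\]
So exactly one of the conditions $\ell(a^+(e))>0$ and $\ell(a^-(e))<0$ holds, namely the one whose sign gives the larger weight. Let $a(e)$ be the exponent vector for that sign. For $e=x^c$, put $a(e):=c$. By \eqref{eq:characters}, the assignment $e\mapsto\chi_ex^{a(e)}$ is a bijection from the basic elements to our basis of $\kk[K]$. Let $\Garsia$ be its inverse. For every basic element,
\[
\varphi(a(e))=\max(\wt^+(e),\wt^-(e)),\qquad\text{and}\qquad \wt^\pm(e)=\varphi(a(e))\iff a(e)\in\sigma^\pm.
\]

Let $e,e'$ be basic, and put $\lambda:=\varphi(a(e))+\varphi(a(e'))$. We check \eqref{eq:modeled} in three cases, using Observation~\ref{obs:products}.
\begin{itemize}
\item If neither cone contains both $a(e)$ and $a(e')$, then every term of $ee'$ has both weights less than $\lambda$. The product in $\kk[K]$ is zero, as required.
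\item If exactly one cone contains both, say $\sigma^+$, then every term of $ee'$ has $\wt^-<\lambda$, and all but one have $\wt^+<\lambda$. The remaining term $e''$ has $\wt^+(e'')=\lambda$. So $a(e'')=a^+(e'')=a(e)+a(e')$, and $e''$ corresponds to the product in $\kk[K]$. The case of $\sigma^-$ is the same.
\item If both cones contain both vectors, then $\ell$ vanishes on them, so $e$ and $e'$ are monomials of $A$. There is then no error term.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:spaces}
The space $K^-$ is contractible, $K^+\simeq\Sigma\RP$, and $K\simeq\Sigma^2\RP$.
\end{lemma}

\begin{proof}
Let $Q$ be the tetrahedron with vertices $u_1,u_2,u_3,v$. The space $K^-$ consists of four copies of $Q$, glued along the three facets that contain $v$. It is a cone with apex $v$.

In $K^+$, consider the part lying over a triangle $\{a_v=\epsilon\}$, where $0<\epsilon<1$. Eight triangles indexed by $\{\pm1\}^3$, glued along $a_{u_j}=0$ by the $j$th sign change, form the boundary of an octahedron. Passing to $G$ divides it by the antipodal map, so this part is $\RP$. Over $a_v=1$ there is a single point, and over $a_v=0$ a single triangle. Thus $K^+$ is the mapping cone of a map from $\RP$ to a triangle, and $K^+\simeq\Sigma\RP$.

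The simplex underlying $K$ is the join of $Q$, on which $\ell<0$, and the triangle $Q'$ with vertices $s_1,s_2,s_3$, on which $\ell>0$. The wall $\ell=0$ is a copy of $Q\times Q'$, and $K$ has a single sheet over it. The part of $K$ over $\ell\leq0$ is obtained by attaching $K^-\times\operatorname{Cone}(Q')$ to the wall along $K^-\times Q'$. Since $Q'$ is a deformation retract of its cone, this part deformation retracts onto the wall. The part over $\ell\geq0$ is the product of $Q'$ with the mapping cone of $K^+\to Q$. Hence $K\simeq\Sigma K^+\simeq\Sigma^2\RP$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negative}]
Propositions~\ref{prop:transfer} and~\ref{prop:models} give presentations $S^\pm\to R_1$ with initial complexes $\Delta^\pm$ homeomorphic to $K^\pm$. Let $I'$ be the kernel of $S^+\otimes S^-\to R_1$. Order monomials by degree, then by degree in the variables of $S^-$, and then by the given orders on $S^+$ and $S^-$. Each variable of $S^-$ is congruent mod $I'$ to a form in $S^+$, so it lies in $\init(I')$. It follows that the initial complex is $\Delta^+$. Exchanging the two factors gives $\Delta^-$.

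Now apply Lemma~\ref{lem:veronese} to $I'$. A Veronese subring of $R_1$ is again a normal Cohen--Macaulay domain, so the first assertion follows from Lemmas~\ref{lem:rings} and~\ref{lem:spaces}. The second follows by applying the same results to $R_2$ and $K$.
\end{proof}

\begin{remark}
The complex $\Delta^-$ is Cohen--Macaulay over every field, being homeomorphic to the cone over four triangles glued along their boundaries. The three-dimensional complex $\Delta^+$ has $H_2=\ZZ/2$, so it is not Cohen--Macaulay in characteristic $2$. Thus Cohen--Macaulayness over $\ZZ$ depends on the term order, although by \cite{CV} Cohen--Macaulayness over $\kk$ does not. For a related appearance of $\RP$, as the resolution complex of a rational singularity, see \cite{payne}.
\end{remark}

Both of our varieties are singular, and our construction produces only $2$-torsion. We do not settle the following.

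\begin{question}
Is every initial complex of a connected smooth projective variety contractible? Can two initial complexes of one ideal differ in their odd torsion?
\end{question}

\section{The positive result}\label{sec:positive}

We now prove Theorem~\ref{thm:positive}. By Lemma~\ref{lem:veronese} we may assume that $S$ is standard graded, and we use the notation of Section~\ref{sec:family}. (For other gradings, $\mu$ is defined after this reduction.) Until Section~\ref{sec:etale}, the ground field is $\CC$. By Lemma~\ref{lem:special-fiber}, part~\ref{item:pi1} amounts to the bijectivity of $\pi_1(X)\to\pi_1(\XX)$.

\subsection{Cohomology, and surjectivity on fundamental groups}

\begin{proof}[Proof of Theorem~\ref{thm:positive}, part~\ref{item:cohomology}]
View $E$ as a local system on $\XX\simeq X_0$. Put $\mathcal E:=\OO_\XX\otimes E$, and let $f:\XX\to\CC$ be the projection. By Lemma~\ref{lem:special-fiber}, the composite
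\[
H^i(|\Delta|,E)\to H^i(\XX,\mathcal E)\to H^i(X_0,\mathcal E|_{X_0})
\]
is an isomorphism for every $i$. In particular, all the base change maps at $t=0$ are surjective. By the theorem on cohomology and base change, near $t=0$ each $R^if_*\mathcal E$ is free and commutes with base change. A basis of $H^i(|\Delta|,E)$ gives a frame for it there. Hence $H^i(|\Delta|,E)\to H^i(X_t,\mathcal E|_{X_t})$ is an isomorphism for small $t$. For $t\neq0$, the map $X\cong X_t\subset\XX$ is homotopic to the inclusion of $X_1$, and the assertion follows.
\end{proof}

\begin{lemma}\label{lem:surjective}
The map $\pi_1(X)\to\pi_1(\XX)$ is surjective.
\end{lemma}

\begin{proof}
Let $\XX'\to\XX$ be a connected covering space, and let $X'$ be its restriction to $X_1$. We must show that $X'$ is connected. Each loop $\{x\}\times S^1$ in $X\times\CC^\times$ bounds a disc in $\XX$, so the part of $\XX'$ over $t\neq0$ is $X'\times\CC^\times$.

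Let $e$ be a locally constant function on this part with values in $\{0,1\}$. At a point over $t=0$, no irreducible component of the germ of $\XX'$ lies in $\{t=0\}$, and $e$ is constant on each component away from $t=0$. Let $J_0$ and $J_1$ be the ideals of the unions of the components where $e=0$ and $e=1$. By the Nullstellensatz, $t^k=f_0+f_1$ for some $k$ and some $f_i\in J_i$, and then $e=f_0/t^k$. Since $e^2=e$, Observation~\ref{obs:closed} shows that $e$ extends holomorphically to $\XX'$. As $\XX'$ is connected, $e$ is constant.
\end{proof}

\subsection{Initial monomials on the universal cover}\label{sec:injective}

Let $\Gamma:=\pi_1(X)$, and let $\tilde X$ be the universal cover. Using Proposition~\ref{prop:count}, fix $m\geq n+1$ so large that $H:=H(m)$ satisfies
\begin{equation}\label{eq:total}
\dim_\Gamma H=\#\{\text{standard monomials of degree }m\}.
\end{equation}
Having fixed $m$, choose $w$ in Setup~\ref{set:family} so that distinct monomials of degree $m$ have distinct weights.

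We need a model of the family that maps to both $X$ and $\XX$.

\begin{lemma}\label{lem:model}
After replacing $w$ by a positive multiple, there is a flat projective family $Y\to\CC$ with reduced special fiber $Y_0$, equal to $X\times\CC^\times$ over $t\neq0$, to which the $\CC^\times$-action and the two natural maps extend, giving
\[
X\xleftarrow{\ q\ }Y\xrightarrow{\ \pi\ }\XX.
\]
The fibers of $\pi$ are connected. For each facet $F$ of $\Delta$, the map $\pi$ is an isomorphism near the generic point of $\PP^F$, and the normalization $Y_F$ of the corresponding component of $Y_0$ is simply connected.
\end{lemma}

\begin{proof}
Let $W$ be the closure of $X\times\CC^\times$ in $X\times\XX$, with normalization $\nu:W^\nu\to W$. Multiplying $w$ by $d$ has the effect of the base change $t\mapsto t^d$. Take $d$ divisible by the multiplicities of all components of the special fiber of $W^\nu$. The new $W^\nu$ then has generically reduced special fiber, and this fiber is reduced because $W^\nu$ is normal.

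Let $Y$ be the finite $W$-scheme defined by the algebra $\nu_*\OO_{W^\nu}\cap\OO_W[1/t]$. It agrees with $W$ over $t\neq0$, and it inherits the action. Also $\OO_Y/t\OO_Y$ embeds in $\nu_*\OO_{W^\nu}/t\,\nu_*\OO_{W^\nu}$, so $Y_0$ is reduced.

The algebra $\pi_*\OO_Y\subset\OO_\XX[1/t]$ is finite over $\OO_\XX$. It equals $\OO_\XX$ by Observation~\ref{obs:closed}, so the fibers of $\pi$ are connected. The local ring of $\XX$ at the generic point of $\PP^F$ is a discrete valuation ring with uniformizer $t$, so $\pi$ is an isomorphism there.

Finally, $Y_F\to\PP^F$ is proper and birational. So $Y_F$ has a dense open subset isomorphic to the complement of a subset of codimension at least $2$ in $\PP^F$. This open set is simply connected. The fundamental group of a dense Zariski open subset of a normal variety surjects onto that of the variety, so $Y_F$ is simply connected too.
\end{proof}

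\begin{setup}[The filtration of $H$]\label{set:filtration}
Let $\tilde Y:=\tilde X\times_XY$, a $\Gamma$-covering of $Y$, with special fiber $\tilde Y_0$. Let $\mathcal L$ be the pullback of $\OO_\XX(m)$ to $\tilde Y$, with the pulled-back metric. Over $t\neq0$, the equations $\xi_i=t^{w_i}x_i$ identify $\mathcal L$ with the pullback of $\OO_X(m)$. In this way each $s\in H$ becomes a $\CC^\times$-invariant section of $\mathcal L$ over $t\neq0$. For $k\in\ZZ$, define
\[
H_k:=\{s\in H: t^ks\text{ extends holomorphically to }\tilde Y\},
\]
and for $s\in H_k$, let $\init_k(s)$ be the restriction of this extension to $\tilde Y_0$. Since $\tilde Y_0$ is reduced, $\init_k(s)$ vanishes at every point if and only if $s\in H_{k-1}$.

The identification of line bundles is algebraic on $Y$, so it has a pole of bounded order along $t=0$. Thus $H_k=H$ for large $k$. Also $\bigcap_kH_k=0$. Indeed, if $s(x)\neq0$, then the curve $t\mapsto(x,t)$ extends to a map $\CC\to\tilde Y$, along which $s$ has finite order at $t=0$.

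For $z\in X_0$, let $\tilde Y_z$ be the preimage of $\pi^{-1}(z)$ in $\tilde Y$. Since $\pi^{-1}(z)$ is connected, $\Gamma$ permutes the connected components of $\tilde Y_z$ transitively. Let $\Gamma_z$ be the stabilizer of one of them. Up to conjugacy, it is the image in $\Gamma$ of the fundamental group of $\pi^{-1}(z)$.
\end{setup}

Our goal is to show that every $\Gamma_z$ is trivial.

\begin{lemma}\label{lem:constant}
For each $k$ and each compact $B\subset\tilde Y_0$, there is a constant $c$ such that
\[
\sum_{\gamma\in\Gamma}\ \sup_{\gamma B}|\init_k(s)|^2\leq c\|s\|^2\qquad\text{for all }s\in H_k.
\]
Furthermore, $\init_k(s)$ is locally constant on each $\tilde Y_z$, as a function with values in the fiber of $\OO_\XX(m)$ at $z$.
\end{lemma}

\begin{proof}
Choose $j\geq0$ so that $t^{k+j}$ clears the pole of the identification in Setup~\ref{set:filtration}. Choose a relatively compact open neighborhood $U$ of $B$ in $\tilde Y$. Multiplication by $t^j$ on the sections of $\mathcal L$ over $U$ is injective. Its image is closed for locally uniform convergence, being the space of sections of a coherent subsheaf. By the open mapping theorem, there is a constant $c_1$ with $\sup_B|g|\leq c_1\sup_U|t^jg|$ for all sections $g$. Hence
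\[
\sup_B|\init_k(s)|\leq c_1\sup_U|t^{k+j}s|\leq c_2\sup_{B'}|s|,
\]
where $B'$ is the image of $\overline U$ in $\tilde X$, and $c_2$ does not depend on $s$. Apply this to all $\Gamma$-translates of $s$, and use \eqref{eq:L2}. This proves the estimate.

It follows that $\init_k(s)$ tends to zero at infinity on each connected component of $\tilde Y_z$. Its absolute value therefore attains a maximum there. By the maximum principle on a connected complex space, it is constant on that component.
\end{proof}

\begin{lemma}[Key lemma on initial terms]\label{lem:key}
Suppose $s\in H_k\setminus H_{k-1}$. Then $k$ is the weight of a standard monomial $\xi^a$ of degree $m$. If $z\in X_0$ is any point with the same support as $a$, then $\init_k(s)$ is not identically zero on $\tilde Y_z$.
\end{lemma}

\begin{proof}
Let $\Omega\subset Y_0$ be the image of the open set where $\init_k(s)\neq0$. It is open and nonempty. By Lemma~\ref{lem:constant}, it is a union of fibers of $\pi$, because each component of $\tilde Y_z$ maps onto $\pi^{-1}(z)$. As $\pi$ is proper, $\Omega$ is the preimage of a nonempty open subset of $X_0$. That subset contains general points of $\PP^F$ for some facet $F$.

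Since $Y_F$ is simply connected, the pullback of $\tilde Y$ to $Y_F$ is a disjoint union of copies of $Y_F$. By the previous paragraph, $\init_k(s)$ pulls back to a nonzero section on one of them. Because $Y_F\to\PP^F$ is proper and birational, this section is a form of degree $m$ in the variables $\xi_i$, $i\in F$. The connected group $\CC^\times$ preserves each copy, and $t^ks$ has weight $k$. So the form has weight $k$. By the choice of $w$, it is a nonzero multiple of a single monomial $\xi^a$. This monomial is supported on $F$, so it is standard.

If $z$ has the same support as $a$, then $z\in\PP^F$ and $\xi^a(z)\neq0$. Our copy of $Y_F$ has a point over $z$, and $\init_k(s)$ does not vanish at the image of that point.
\end{proof}

\begin{prop}\label{prop:trivial-on-fibers}
The group $\Gamma_z$ is trivial for every $z\in X_0$.
\end{prop}

\begin{proof}
For each standard monomial $\xi^a$ of degree $m$, choose any point $z_a\in X_0$ with the same support. Choose a point $y_a$ in the component of $\tilde Y_{z_a}$ stabilized by $\Gamma_{z_a}$, and put $k:=w\cdot a$. Identifying the fiber of $\OO_\XX(m)$ at $z_a$ with $\CC$, consider the equivariant map
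\[
H_k\to\ell^2(\Gamma),\qquad s\mapsto\big(\init_k(s)(\gamma y_a)\big)_{\gamma\in\Gamma}.
\]
By Lemma~\ref{lem:constant} it is bounded, and its image consists of right $\Gamma_{z_a}$-invariant functions. The orbit of $y_a$ meets every component of $\tilde Y_{z_a}$, so by Lemma~\ref{lem:key} the kernel is $H_{k-1}$.

For all other values of $k$, Lemma~\ref{lem:key} gives $H_k=H_{k-1}$. The filtration is therefore finite, and by descending induction its terms are closed. Adding up the dimensions of the quotients, we get
\[
\dim_\Gamma H\leq\sum_a\frac1{|\Gamma_{z_a}|},
\]
where the sum is over the standard monomials of degree $m$. By \eqref{eq:total}, the left side is the number of terms in the sum. So every $\Gamma_{z_a}$ is trivial. Since $m\geq n+1$, the support of any point of $X_0$ is the support of a standard monomial of degree $m$. Thus any point can be chosen as one of the $z_a$.
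\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}, part~\ref{item:pi1}]
By Proposition~\ref{prop:trivial-on-fibers}, the $\Gamma$-covering $\tilde Y\to Y$ is trivial on every fiber of $\pi$. Since $\pi$ is proper, each point of $\XX$ has a neighborhood $U$ such that the covering is trivial on $\pi^{-1}(U)$. The transition functions are locally constant, hence constant on the connected fibers of $\pi$, so they descend to $\XX$. They define a $\Gamma$-covering of $\XX$ whose restriction to $X_1$ is $\tilde X$. Its monodromy $\pi_1(\XX)\to\Gamma$ is a left inverse of $\pi_1(X)\to\pi_1(\XX)$. So the latter map is injective, and it is surjective by Lemma~\ref{lem:surjective}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose $X$ is connected and normal. Among the variables that do not vanish identically on $X$, let $x_i$ be the one of least weight, and let $X^\circ:=\{x_i\neq0\}$. The map $X^\circ\times\CC^\times\to\XX$ extends to $X^\circ\times\CC$, and it sends $X^\circ\times\{0\}$ to the $i$th coordinate point $z$. Since $X^\circ\times\CC$ is normal, it maps to $W^\nu$ and hence to $Y$. So the inclusion $X^\circ\to X$ factors through $\pi^{-1}(z)$. It is trivial on fundamental groups by Proposition~\ref{prop:trivial-on-fibers}, and surjective on them by normality. Therefore $X$ is simply connected, and so is $|\Delta|$.

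The statement about ASLs follows from Setup~\ref{set:initial}. The straightening law makes the product of two distinct minimal elements of $P$ zero. So if $R$ is a domain, then $P$ has a least element, and its order complex is a cone.
\end{proof}

\begin{remark}
Example~\ref{ex:nodal} shows that normality cannot be dropped from the first part of the corollary. The corollary also excludes complexes that satisfy all the conditions conjectured in \cite{CDV}. For instance, a triangulated Poincar\'e homology sphere with one facet removed is Cohen--Macaulay and acyclic over every field, but it is not an initial complex of any normal complex variety.
\end{remark}

\subsection{Arbitrary characteristic}\label{sec:etale}

For finite covers, the argument of Section~\ref{sec:injective} needs no analysis.

\begin{proof}[Proof of Theorem~\ref{thm:positive}, part~\ref{item:etale}]
Projective spaces have no nontrivial finite \'etale covers. So, by gluing as in Lemma~\ref{lem:special-fiber}, the \'etale fundamental group of $X_0$ is the profinite completion of $\pi_1(|\Delta|)$. Restrict $\XX$ to $\kk[[t]]$. The geometric generic fiber is a base change of $X$, so it has the same \'etale fundamental group as $X$. The family is flat and proper with geometrically reduced fibers, so the specialization map from this group to that of $X_0$ is surjective. For both facts see \cite[Expos\'e~X]{SGA1}. It remains to show that every finite Galois \'etale cover $\tilde X\to X$, say with group $\Gamma$, extends to an \'etale cover of $\XX$ after a finite extension of $\kk[[t]]$.

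Put $H:=H^0(\tilde X,\OO(m))$. Euler characteristics are multiplicative in finite \'etale covers, by Riemann--Roch for singular schemes \cite[Section~18.3]{fulton}. So \eqref{eq:total} holds for large $m$, with $\dim_\Gamma:=|\Gamma|^{-1}\dim_\kk$. Choose $m$ and $w$ as before.

By the reduced fiber theorem \cite{BLR}, after a finite extension $\kk[[t]]\subset\kk[[\tau]]$, the scheme $W$ of Lemma~\ref{lem:model} has a finite modification $Y$ that is flat, has the same generic fiber, and has reduced special fiber. The last two paragraphs of the proof of that lemma apply to $Y$ and the base change of $\XX$, with purity of the branch locus giving the simple connectedness of $Y_F$. Filter $H$ as in Setup~\ref{set:filtration}, using powers of $\tau$ and indexing them by their $t$-adic valuations $k$.

The fibers $\tilde Y_z$ are now proper, so $\init_k(s)$ is constant on the points of each of their connected components. The proof of Lemma~\ref{lem:key} goes through in the Zariski topology, once we justify the assertion about weights. At the generic point of $\PP^F$, the rational map $\XX\dashrightarrow X$ is defined before any base change, and it is $\mathbb G_m$-invariant. Near that point, $\tilde Y$ is therefore the base change of a $\mathbb G_m$-equivariant \'etale cover of an open subset of $\XX$. So if $\init_k(s)$ is nonzero on a copy of $Y_F$, then $k$ is an integer, and the resulting form is a scalar multiple of the restriction of $t^ks$. It has weight $k$, as required.

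The count in Proposition~\ref{prop:trivial-on-fibers} now shows that $\tilde Y\to Y$ is trivial over $\pi^{-1}(z)$ for every closed point $z\in X_0$. It is then trivial on all infinitesimal neighborhoods of that fiber. Since $\pi_*\OO_Y=\OO_\XX$, the theorem on formal functions shows that the direct image of $\OO_{\tilde Y}$ is a finite \'etale algebra at every such $z$, and hence everywhere. It defines the required extension of $\tilde X$.
\end{proof}

\end{document}
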